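\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bO}{\mathbf O}
\newcommand{\bK}{\mathbf K}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bm}{\mathbf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ha}{H^{\rm aff}}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\rad}{rad}
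\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Grading by the invariant form in type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the invariant form on the Weyl modules of cyclotomic Schur algebras and on the standard modules of cyclotomic rational Cherednik algebras, in characteristic zero. We prove Yvonne's conjecture that the layers of the Jantzen filtration are counted by Uglov's canonical basis, in every level. We also prove its extension to arbitrary multicharges and its analogue for Specht modules. For the Cherednik algebra of $G(r,1,n)$ we show that the Jantzen layers are semisimple at every complex parameter. The proofs combine the valuations of seminormal norms with the hard Lefschetz theorem.
\end{abstract}
\maketitle

\section{\bf Introduction}

The subject of this paper is the relation between invariant forms and gradings for the Hecke, Schur and Cherednik algebras of the groups $G(r,1,n)$. Our starting points are Ryom-Hansen's paper [RH] and a conjecture of Yvonne [Y].

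\medskip

Ryom-Hansen showed that restriction and induction rescale the form on Specht subquotients by scalars whose cyclotomic valuations are the exponents in the Fock space of [LLT]. He proposed the form as the origin of a grading in the sense of [AJS]. These valuations control Gram determinants, and so they determine the {\em sum} of the terms of the Jantzen filtration. The complete statement should be that {\em each layer} is given by the canonical basis. In level one this was conjectured in [LLT], [LT] and proved by Shan [Sh]. In higher level it is Yvonne's conjecture. Griffeth [Gr] poses the problem of the Jantzen multiplicities for Cherednik algebras, and [GN] describes the filtration on diagonalizable standard modules.

\medskip

Gradings have since been constructed by other means [BK], [SW], [We1]. On the highest weight categories they are Koszul, and the graded decomposition numbers are given by the canonical basis [RSVV], [Lo], [SVV], [Mk], [We1]. This settles Yvonne's conjecture at $q=1$ and determines the radical filtration. It leaves the comparison with the form open; the remark on Jantzen multiplicities in the introduction of [We1] presupposes that comparison. Mathas [M2] records that the Jantzen and grading filtrations are known to agree only in level one, and we know of no later proof.

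\medskip

We show that they agree in every level, for roots of unity of any order $e\ge2$, and for Cherednik algebras with any multicharge. This is Theorem \ref{main}. Its main ingredient is the semisimplicity of the Jantzen layers, which we prove without any integrality condition on the parameters (Theorems \ref{schur} and \ref{cher}).

\medskip

We construct two lattices geometrically, and the hard Lefschetz theorem determines their relative position. A valuation count of the kind made in [RH] then forces them to be the standard module and its dual. Hard Lefschetz was applied to Jantzen filtrations by Grojnowski (see [FH]) and by Soergel [So], through the ``fundamental example'' of [BL]. Recent work in this direction includes [FH], [Ci] and [Dr], of which [FH] and [Dr] also use hyperbolic restriction. Our torus action is not contracting, and we make it so by a partial Fourier transform. That our algebras are related to sheaves on quiver representations is due to Stroppel and Webster [SW], [We1], [We2]. We prove the deformed versions that we need by adapting the residue construction of [GKV].

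\medskip

Section 2 fixes notation. Section 3 contains the geometry, and Section 4 restates it in terms of operators on polynomials. Sections 5 and 6 treat Weyl modules and Cherednik algebras. The last section makes the comparison with the Fock space.

\section{\bf Preliminaries}

Let $\bO=\C[[\eps]]$, with fraction field $\bK$ and valuation $\ord$. A bar denotes reduction modulo $\eps$. For lattices $M,N$ in a finite dimensional $\bK$-space, let $J^m\subseteq\bar M$ be the image of $M\cap\eps^mN$, and put
$$[N:M]=\sum_{m\in\Z} m\,\dim J^m/J^{m+1}.$$
If $M\subseteq N$, this is the length of $N/M$. Multiplying $M$ or $N$ by a power of $\eps$ only shifts the filtration. Suppose that $M$ has a nondegenerate symmetric $\bO$-valued form and that $N=M^\vee$ is the dual lattice. Then $J^\bullet$ is the {\em Jantzen filtration}, and $[M^\vee:M]$ is the valuation of the Gram determinant.

\medskip

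Multipartitions have $r$ components. A node $b$ lies in a component $k(b)\in\{1,\dots,r\}$, and its content $\ct(b)$ is its column number minus its row number. Rows are ordered first by component and then from top to bottom. The tableau $t^\lambda$ has $1,\dots,n$ entered along the rows in this order, and $\Sym_\lambda$ is its row stabilizer. We write $t(i)$ for the node of a tableau $t$ containing $i$. For a single partition $\mu$ and any function $\phi$ on $\Z$, induction on $|\mu|$ gives
\begin{equation}\label{addrem}
\phi(0)+\sum_{a\in\mu}\bigl(\phi(\ct a+1)+\phi(\ct a-1)-2\phi(\ct a)\bigr)
=\sum_{a\ \rm addable}\!\phi(\ct a)-\!\sum_{a\ \rm removable}\!\phi(\ct a).
\end{equation}

Let a Young subgroup $W\subseteq \Sym_n$ act on a polynomial or Laurent polynomial ring $R$ in $\tau_1,\dots,\tau_n$. Its positive roots are the $\tau_j-\tau_i$ with $i<j$ in the same orbit. Recall that $\End_{R^W}(R)$ is the free left $R$-module on the Demazure operators
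\begin{equation}\label{dem}
\partial_w=\pm\rho_w^{-1}\,w+\text{terms lower in the Bruhat order}.
\end{equation}
Here $\partial_i=(\tau_{i+1}-\tau_i)^{-1}(1-s_i)$, and $\rho_w$ is the product of the positive roots made negative by $w^{-1}$.

\section{\bf Hyperbolic restriction}

In this section varieties are over $\overline{\mathbb F}_p$, where $p$ divides none of the nonzero weights of $\Gm$ that occur. Sheaves have coefficients in $\overline{\mathbb Q}_\ell\cong\C$, and Tate twists are omitted. We identify $H^*_{\Gm}({\rm pt})$ with $\C[\eps]$, where $\deg\eps=2$. We call a complex {\em pure} if it is a summand of one that comes from a pure complex over a finite field. We use the following facts.
\begin{enumerate}
\item[(P1)] Proper direct images preserve purity. A pure complex, equivariant or not, is a sum of shifted simple perverse sheaves. An extension of pure complexes of equal weight over a finite field splits over $\overline{\mathbb F}_p$. See [BBD, \S5], [BL], [Su].
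\item[(P2)] If $f$ is projective and $\cF$ is pure and perverse, the $m$th power of a relatively ample class gives ${}^pH^{-m}f_*\cF\cong{}^pH^mf_*\cF$ [BBD, 5.4.10].
\item[(P3)] The Fourier--Deligne transform of a vector bundle is an equivalence preserving perversity and purity [La], [KL].
\item[(P4)] Let $\Gm$ act on the fibres of a vector bundle $\pi$ with positive weights, and let $i_0$ be the zero section. Then $i_0^*=\pi_*$ and $i_0^!=\pi_!$ on equivariant complexes. Hence both functors preserve purity [Br].
\end{enumerate}

Let $E=E_-\oplus E_0\oplus E_+$ be a representation of $\Gm$, decomposed by the signs of the weights. For an equivariant complex $\cF$ on $E$, let $\cF'$ be its Fourier transform along $E_-$. It is an equivariant complex on $E'=E_-^*\oplus E_0\oplus E_+$, and (P4) applies to $\pi:E'\to E_0$. Let $i_1$ be the embedding of $E'\setminus E_0$.

Fix a simple perverse sheaf $\cG$ on $E_0$, and let $\varrho:E_0\times B\Gm\to E_0$ be the projection. For an equivariant complex $\cC$ on $E_0$ we define a graded $\C[\eps]$-module
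$$\Gamma(\cC)=\bigoplus_m\Hom(\cG,{}^pH^m\varrho_*\cC).$$
If $\cC$ is pure, then $\Gamma(\cC)$ is free, with one generator of degree $m$ for each summand $\cG[-m]$. Put
$$M(\cF)=\Gamma(i_0^!\cF'),\qquad N(\cF)=\Gamma(i_0^*\cF').$$

\begin{lemma}\label{HL}
Let $\cF$ be pure and perverse. Then $M(\cF)$ and $N(\cF)$ have homogeneous bases $\{m_k\}$ and $\{n_k\}$ such that the natural map sends $m_k$ to $\eps^{e_k}n_k$, where $e_k=\deg m_k=-\deg n_k$.
\end{lemma}

\begin{proof}
Both modules are free, by (P3) and (P4). Since $\cF'$ is perverse, $M(\cF)$ is generated in degrees $\ge0$ and $N(\cF)$ in degrees $\le0$. Consider the triangle
$$i_0^!\cF'\longrightarrow i_0^*\cF'\longrightarrow(\pi i_1)_*i_1^*\cF'.$$
The sheaf $i_1^*\cF'[-1]$ descends to a pure perverse sheaf on the stack $[(E'\setminus E_0)/\Gm]$. Let $\cF''$ be its direct image on the coarse space $E_0\times\mathbb P$, where $\mathbb P$ is a weighted projective space. On each standard chart, $\cF''$ is the invariant part of a direct image under the quotient by a finite group. So $\cF''$ is pure and perverse.

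The functor $\varrho_*$ takes the third term of the triangle to the direct image of $\cF''[1]$ on $E_0$, and $\eps$ acts there as a nonzero multiple of an ample class. All terms of the long exact sequence of perverse cohomology are semisimple, so it stays exact under $\Hom(\cG,-)$. The third term gives a finite dimensional module $C$. As the other two modules are free, we obtain an exact sequence $0\to M(\cF)\to N(\cF)\to C\to0$. By (P2),
$$\eps^m:C^{-1-m}\xrightarrow{\ \sim\ }C^{-1+m}\qquad(m\ge0).$$

Choose homogeneous bases in Smith normal form, with $m_k\mapsto\eps^{e_k}n_k$. If $e_k>0$, the degrees of the corresponding cyclic summand of $C$ are symmetric about $-1$. Thus $\deg n_k=-e_k$ and $\deg m_k=e_k$. If $e_k=0$, the common degree of $m_k$ and $n_k$ is both $\ge0$ and $\le0$.
\end{proof}

Now let $G$ be a product of general linear groups of total rank $n$, with Weyl group $W$ and Borel subgroup $B$. Put $R=\C[\eps,\tau_1,\dots,\tau_n]$ and $Z=R^W$. We regard weights of $G\times\Gm$ as linear forms in $R$. For $\eta\in\Z^n$, evaluation at $\eta$ means $\tau_i\mapsto\eta_i\eps$. We write the value of a linear form $\alpha$ as $\alpha(\eta)\eps$.

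Let $E$ be a representation of $G\times\Gm$. Choose finitely many parabolic subgroups $P_j\supseteq B$, with Weyl groups $W_j$ and nilradicals $\mathfrak n_j$, and $P_j\times\Gm$-stable subspaces $F_j\subseteq E$. Put $Y_j=G\times^{P_j}F_j$. Let $\cL_j$ be the direct image of $\C[\dim Y_j]$ under the projective map $Y_j\to E$, and define
$$\cL=\bigoplus_j\cL_j,\qquad \cA=\Ext^*_{G\times\Gm}(\cL,\cL).$$
The algebra $\cA$ has idempotents $1_j$, and $H^*_{G\times\Gm}(Y_j)=R^{W_j}$ maps to $1_j\cA1_j$. Summing over weights, we put
\begin{equation}\label{D}
D(j,\eta)=\sum_{\alpha\in F_j}\sgn\alpha(\eta)-\sum_{\rho\in\mathfrak n_j}\sgn\rho(\eta).
\end{equation}
Fix $\chi\in\Z^n$ and map $Z$ to $\bK$ by evaluation at $\chi$. For an $\cA\otimes_Z\bK$-module $V$, let $V_{j,\eta}$, with $\eta\in W_j\backslash W\chi$, be the generalized eigenspaces of $R^{W_j}$ on $1_jV$.

\begin{thm}\label{geo}
Every simple $\cA\otimes_Z\bK$-module $V$ contains $\cA$-stable $\bO$-lattices $M,N$ such that
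\begin{enumerate}
\item[(a)] the layers $J^m/J^{m+1}$ of $\bar M$ are semisimple $\cA$-modules;
\item[(b)] $[1_jN:1_jM]=\sum_\eta D(j,\eta)\dim V_{j,\eta}$ for every $j$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Gm$ act on $E$ through the cocharacter $(\chi,1)$, and put $\cC=i_0^*\cL'$. We first identify $V$, as in [CG, \S8.6]. The algebra $\cA$ is the equivariant Borel--Moore homology of the varieties $Y_j\times_EY_{j'}$, which are paved by affine spaces. Hence $\cA\otimes_Z\C[\eps]=\Ext^*_{\Gm}(\cL,\cL)$. A power of $\eps$ kills $i_1^*\cL'$. So (P3) and the triangle $i_{1!}i_1^*\cL'\to\cL'\to i_{0*}\cC$ give
$$\cA\otimes_Z\bK\cong\Ext^*(\cC,\cC)\otimes_\C\bK.$$
Since $\cC$ is pure, the simple modules of $\Ext^*(\cC,\cC)$ are the multiplicity spaces of its simple perverse summands. Thus $V=N(\cL)\otimes\bK$ for a suitable $\cG$. Take $M=M(\cL)\otimes\bO$ and $N=N(\cL)\otimes\bO$.

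\medskip

Write $\cL=\bigoplus_b\cF_b\otimes U_b$, with distinct simple perverse sheaves $\cF_b$ and graded vector spaces $U_b$. By Lemma \ref{HL},
$$J^m=\bigoplus_b\overline{M(\cF_b)}{}^{\,\ge m}\otimes U_b.$$
Extensions of positive degree between the $\cF_b$ therefore act as zero on the layers. The quotient of $\cA$ by the ideal they span is $\prod_b\End(U_b)$. This proves (a).

\medskip

By (P2), the shifts with which each $\cF_b$ occurs in $\cL_j$ are symmetric about $0$. So Lemma \ref{HL} shows that $-[1_jN:1_jM]$ is the sum of the degrees of a homogeneous basis of $N(\cL_j)$. We compute this sum.

By base change, $i_0^*\cL_j'$ is the direct image with compact supports of $\C[\dim Y_j+\dim E_-]$ from the preimage of $E_0\oplus E_-$ in $Y_j$. The fixed components $Y_\eta$ of $Y_j$ are indexed by $\eta\in W_j\backslash W\chi$. Their repelling sets stratify this preimage. Let $n_+$ and $n_-$ count the positive and negative weights normal to $Y_\eta$. The repelling set is an affine space bundle of rank $n_-$ over $Y_\eta$, and $n_+-n_-=D(j,\eta)$. Hence $i_0^*\cL_j'$ is a successive extension of the complexes
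$$\cC_\eta[D(j,\eta)+\dim E_-],$$
where $\cC_\eta$ is the direct image of $\C[\dim Y_\eta]$ under the projective map $Y_\eta\to E_0$. With Tate twists restored, these are pure of the same weight, so the extensions split.

The action of $R^{W_j}$ respects this filtration. On the piece $\eta$ it is evaluation at $\eta$ plus nilpotent operators. So $\cG$ occurs $\dim V_{j,\eta}$ times in $\cC_\eta$, with shifts symmetric about $0$ by (P2). We obtain (b) with $D+\dim E_-$ in place of $D$. Multiplying $N$ by $\eps^{\dim E_-}$ removes this constant.
\end{proof}

\section{\bf Pairs of modules}

We need an elementary description of $\cA$. By a {\em pair} we mean a module together with a submodule. A morphism of pairs is a module map that respects the submodules. Write $\eu(F)$ for the product of the weights of $F$. The equivariant cohomologies of the stalk and the costalk of $\cL_j$ at $0$ form the pair of $Z$-modules
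$$\Lambda_j=\bigl(R^{W_j}\supseteq\eu(F_j)R^{W_j}\bigr).$$
We impose the following condition.

\medskip
\noindent$(*)$ {\em The distinct $W$-conjugates of the weights of the $F_j$ are nonzero and pairwise nonproportional, and each has multiplicity one in $E$.}

\begin{lemma}\label{pairs}
If $(*)$ holds, the natural map $\cA\to\End(\bigoplus_j\Lambda_j)$ is an isomorphism. If $P_j=P_{j'}=B$, then $\Hom(\Lambda_{j'},\Lambda_j)$ has a left $R$-basis
\begin{equation}\label{lead}
\psi_w=\pm\rho_w^{-1}\eu\bigl(F_j/(F_j\cap wF_{j'})\bigr)\,w+\text{lower terms}\qquad(w\in W).
\end{equation}
\end{lemma}

\begin{proof}
The sheaf attached to $(P_j,F_j)$ is a shifted summand of the one attached to $(B,F_j)$. We may therefore assume that all $P_j=B$. The variety $Y_j\times_EY_{j'}$ is stratified by vector bundles with fibre $F_j\cap wF_{j'}$ over $G/(B\cap wBw^{-1})$. The classes $\psi_w$ of their closures form a left $R$-basis of $1_j\cA1_{j'}$. Fixed point localization gives (\ref{lead}): the leading coefficient is the Euler class of the tangent space of $Y_j$ divided by that of the stratum. In particular the map is injective.

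Let $g=\sum g_ww$ be a morphism of pairs, and let $w$ be maximal with $g_w\ne0$. Both $g$ and $\eu(F_j)^{-1}g\eu(F_{j'})$ lie in $\End_Z(R)$. By (\ref{dem}),
$$\rho_wg_w\in R\qquad\text{and}\qquad\rho_wg_w\eu(wF_{j'})\in\eu(F_j)R.$$
By $(*)$, it follows that $\eu(F_j/(F_j\cap wF_{j'}))$ divides $\rho_wg_w$. Subtract a multiple of $\psi_w$ and use induction.
\end{proof}

\noindent{\bf Remark:} Morphisms of pairs commute with flat base change. So Theorem \ref{geo} also applies when $R$ is replaced by its completion $\hat R=\C[[\eps,\tau_1,\dots,\tau_n]]$. By rescaling $\eps$, we may allow $\chi$ and the coefficients of $\eps$ in the weights to be rational. Below, $E$ is always a space of framed quiver representations. It is defined in every characteristic and the pairs do not depend on $p$, so we can take $p$ large.

\section{\bf Weyl modules}

Let $\zeta,\xi_1,\dots,\xi_r\in\C^\times$ be arbitrary. Choose $\theta_1,\dots,\theta_r\in\mathbb Q$ with $\theta_k-\theta_{k+1}\ge n$, and put
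\begin{equation}\label{par}
v=\zeta\exp(\eps),\qquad Q_k=\xi_k\exp(\theta_k\eps).
\end{equation}
Let $\Ha$ be the affine Hecke algebra of $GL_n$ over $\bO$, normalized by $(T_i-v)(T_i+1)=0$ and $T_iX_iT_i=vX_{i+1}$. Its quotient by $\prod_k(X_1-Q_k)$ is the Ariki--Koike algebra $H$, which is split semisimple over $\bK$. For a multipartition $\mu$ of $n$, let $k_i$ be the component of $t^\mu(i)$, and put
$$x_\mu=\sum_{w\in\Sym_\mu}T_w,\qquad u_\mu=\prod_i\prod_{k>k_i}(X_i-Q_k),\qquad m_\mu=u_\mu x_\mu=x_\mu u_\mu.$$
The cyclotomic Schur algebra is $\cS=\End_H(\bigoplus_\mu m_\mu H)$. It has idempotents $1_\mu$.

We recall the following from [DJM]. The algebra $\cS$ has a cellular basis consisting of the maps
\begin{equation}\label{djm}
m_\nu\longmapsto m_{\mathsf{ST}}=\sum_{s,t}T_{w_s}m_\lambda T_{w_t^{-1}}.
\end{equation}
Here $\mathsf S,\mathsf T$ are semistandard $\lambda$-tableaux of types $\mu,\nu$. The sum is over the standard tableaux $s=w_st^\lambda$ and $t=w_tt^\lambda$ that give $\mathsf S$ and $\mathsf T$ when each entry is replaced by its row in $t^\mu$, respectively $t^\nu$. The cell module $\Delta=\Delta(\lambda)$ is the Weyl module. It is generated by $1_\lambda\Delta$, which is spanned by a vector of norm $1$. For $\omega=(\emptyset,\dots,\emptyset,(1^n))$, the space $1_\omega\Delta$ is the Specht module with its usual form.

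The inclusion $m_\mu H\subseteq H$ is an element of $\cS$. It sends the basis vector $\mathsf S$ of $1_\mu\Delta$ to the sum of the corresponding basis vectors $s$ of $1_\omega\Delta$. Therefore
\begin{equation}\label{split}
1_\mu\Delta\longrightarrow1_\omega\Delta\quad\text{is a split injection of $\bO$-modules.}
\end{equation}

For a node $b$ put $X_b=Q_{k(b)}v^{\ct b}$ and $\theta(b)=\theta_{k(b)}+\ct b$. Over $\bK$ the Specht module has an orthogonal seminormal basis $\{f_t\}$, unitriangular with respect to the cellular basis, with $X_if_t=X_{t(i)}f_t$. Up to units, the norms $\gamma_t=\langle f_t,f_t\rangle$ satisfy
\begin{equation}\label{gamma}
\gamma_{t^\lambda}=\Bigl(u_\lambda\prod_{\substack{i<j\\ \text{in one row}}}\frac{vX_j-X_i}{X_j-X_i}\Bigr)(t^\lambda),\qquad
\frac{\gamma_{s_it}}{\gamma_t}=\frac{(vX_b-X_a)(vX_a-X_b)}{(X_b-X_a)^2}.
\end{equation}
In the second formula $t$ and $s_it$ are standard, and $a=t(i)$ is in an earlier row than $b=t(i+1)$. See [JM, \S3] and [M1, \S2].

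\medskip

We now describe $\cS$ by pairs. The algebra $\Ha$ acts faithfully on $\cP=\bO[X_1^{\pm1},\dots,X_n^{\pm1}]$ by $T_i=(vX_{i+1}-X_i)\partial_i-1$. Put
$$\delta=\prod_{i<j}(vX_j-X_i),\qquad U=\prod_{i,k}(X_i-Q_k).$$
Let $\delta^\mu$ be the part of $\delta$ with $i,j$ in one row of $t^\mu$. Let $\partial_\mu$ be the Demazure operator of the longest element of $\Sym_\mu$. Then $x_\mu$ acts as $\delta^\mu\partial_\mu$. Indeed both operators are multiples of the antisymmetrizer of $\Sym_\mu$, and they have the same leading coefficient. The polynomial $\delta_\mu=\delta U/\delta^\mu u_\mu$ is $\Sym_\mu$-invariant. We define pairs of $\cP^{\Sym_n}$-modules
$$\Lambda_\mu=\bigl(\cP^{\Sym_\mu}\supseteq\delta_\mu\cP^{\Sym_\mu}\bigr).$$
Multiplication by $\delta^\mu u_\mu$ is a morphism $\iota_\mu:\Lambda_\mu\to\Lambda_\omega$, and $\partial_\mu$ is a morphism $\Lambda_\omega\to\Lambda_\mu$. They satisfy $\iota_\mu\partial_\mu=m_\mu$.

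\begin{lemma}\label{aff}
The map $\phi\mapsto\iota_\mu\phi\,\partial_\nu$ is a bijection $\Hom(\Lambda_\nu,\Lambda_\mu)\to m_\mu\Ha\cap\Ha m_\nu$.
\end{lemma}

\begin{proof}
The $T_i$ preserve $\delta\cP$. The leading coefficient of $T_w$ is $\pm\rho_w^{-1}$ times the product of those factors of $\delta$ that do not divide $w\delta$. The argument of Lemma \ref{pairs} now gives
$$\Ha=\End(\cP\supseteq\delta\cP)=\End(\Lambda_\omega).$$
Moreover, {\em an element $g\in U^{-1}\Ha$ lies in $\Ha$ as soon as it preserves one of $\cP$ and $\delta\cP$.} In the first case $g\delta\cP\subseteq\cP\cap U^{-1}\delta\cP=\delta\cP$. In the second case, both of the coprime symmetric polynomials $U$ and $\prod_{i\ne j}(vX_j-X_i)$ multiply $g\cP$ into $\cP$.

We also use that $g\in\Ha$ lies in $x_\mu\Ha$ whenever $T_ig=vg$ for all $s_i\in\Sym_\mu$, and similarly on the right. This holds because $\Ha$ is free over the Hecke algebra of $\Sym_\mu$.

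Let $h=\iota_\mu\phi\,\partial_\nu\in\Ha$. The operator $u_\mu^{-1}h$ maps $\cP$ into $\delta^\mu\cP^{\Sym_\mu}=x_\mu\cP$. By the two observations it lies in $x_\mu\Ha$. The operator $hu_\nu^{-1}$ preserves $\delta U\cP$, because $u_\nu^{-1}\delta U\cP\subseteq\delta_\nu\cP$. Since $\partial_\nu T_i=v\partial_\nu$ for $s_i\in\Sym_\nu$, it lies in $\Ha x_\nu$. So the map is well defined. It is injective because $\iota_\mu$ is injective and $\partial_\nu\cP=\cP^{\Sym_\nu}$.

Conversely, let $h=m_\mu h_1=h_2m_\nu$. Then $h$ kills $\ker\partial_\nu$ and has image in $\iota_\mu\cP^{\Sym_\mu}$. So $h=\iota_\mu\phi\,\partial_\nu$ for some $\phi:\cP^{\Sym_\nu}\to\cP^{\Sym_\mu}$. The operator $\iota_\mu\phi=h_2\iota_\nu$ maps $\delta_\nu\cP^{\Sym_\nu}$ into $\delta U\cP$. Hence $\phi$ is a morphism of pairs.
\end{proof}

If $\iota_\mu\phi=h_2\iota_\nu$ as in this proof, we let $\phi$ act from $m_\nu H$ to $m_\mu H$ as left multiplication by $h_2$. This defines an algebra homomorphism.

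\begin{lemma}\label{surj}
The homomorphism $\End(\bigoplus_\mu\Lambda_\mu)\to\cS$ is surjective.
\end{lemma}

\begin{proof}
Read the sum (\ref{djm}) in $\Ha$. By Lemma \ref{aff} and symmetry, it suffices to show that it lies in $m_\mu\Ha$.

Let $I_k(\mu)$ be the initial interval of entries in the first $k$ components of $t^\mu$. Since $\mathsf S$ is semistandard, $w=w_s$ satisfies $I_k(\mu)\subseteq wI_k(\lambda)$ for all $k$. This condition passes to all $w\le w_s$, and it implies that $u_\mu$ divides $w(u_\lambda)$. Thus the coefficients of $u_\mu^{-1}T_{w_s}u_\lambda\in U^{-1}\Ha$ have denominators prime to $U$. This operator therefore preserves $\cP$ and lies in $\Ha$. Hence $u_\mu^{-1}m_{\mathsf{ST}}\in\Ha$.

Finally, $\sum_sT_{w_s}x_\lambda$ is the sum of the $T_w$ over a double coset $\Sym_\mu w\Sym_\lambda$. So $T_im_{\mathsf{ST}}=vm_{\mathsf{ST}}$ for $s_i\in\Sym_\mu$. These $T_i$ commute with $u_\mu$, and we get $u_\mu^{-1}m_{\mathsf{ST}}\in x_\mu\Ha$.
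\end{proof}

\begin{thm}\label{schur}
For the parameters $(\ref{par})$, the Jantzen layers of every Weyl module $\bar\Delta(\lambda)$ are semisimple.
\end{thm}

\begin{proof}
The ring $\cP^{\Sym_n}$ acts on $\Delta$ by a character. Modulo $\eps$, this is evaluation at a point $\ba\in(\C^\times)^n$, which we order so that equal coordinates are adjacent. Complete at this point and put $X_i=\ba_i\exp(\tau_i)$. Let $G=\prod_{z}GL(V_z)$, where $\dim V_z$ is the multiplicity of $z$ in $\ba$.

The completed pair $\Lambda_\mu$ has one summand for each $\Sym_\mu$-orbit in $\Sym_n\ba$. We carry a point of each orbit to $\ba$ by the permutation that keeps equal coordinates in order. At a given point, $vX_j-X_i$ is either a unit or a unit times $\tau_j-\tau_i+\eps$. Similarly, $X_i-Q_k$ is a unit or a unit times $\tau_i-\theta_k\eps$. These linear forms are weights of
$$E=\bigoplus_z\Hom(V_{\zeta z},V_z)\oplus\bigoplus_kV_{\xi_k},$$
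where $\Gm$ acts with weights $1$ and $-\theta_k$ respectively.

The factors of $\delta_\mu$ are the $vX_j-X_i$ with $i$ in an earlier row than $j$, and the $X_i-Q_k$ with $k\le k_i$. The corresponding weight spaces span a subspace stable under the parabolic subgroup defined by the rows. So every summand is a completed pair as in Section 4. Condition $(*)$ holds because the $\theta_k$ are distinct. By Lemma \ref{surj}, we may apply Theorem \ref{geo} to $V=\Delta\otimes\bK$. The coordinates of $\chi$ are the numbers $\theta(b)$ for $b\in\lambda$.

\medskip

Write $D(t)$ for the number (\ref{D}) attached to $f_t\in1_\omega V$, and $D(\lambda)$ for the one attached to $1_\lambda V$. The eigenvalue on $1_\lambda V$ is that of $t^\lambda$, since $\iota_\lambda$ maps this line to $\bK f_{t^\lambda}$. We claim that
\begin{equation}\label{claim}
D(t)-D(\lambda)=\ord\gamma_t.
\end{equation}
A factor $vX_b-X_a$, $X_b-X_a$ or $X_a-Q_k$ contributes to $D$ only when it vanishes modulo $\eps$. Its sign is then the sign of $\theta(b)-\theta(a)+1$, $\theta(b)-\theta(a)$ or $\theta(a)-\theta_k$, respectively. If that number is nonzero, the factor has valuation $1$.

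The difference $D(t^\lambda)-D(\lambda)$ involves exactly the factors in the first formula of (\ref{gamma}). All their signs are positive, by the assumption on the $\theta_k$. This proves (\ref{claim}) for $t^\lambda$. In the second formula we have $\theta(a)-\theta(b)>1$. Passing from $t$ to $s_it$ removes the negative weight $vX_b-X_a$ and adds the positive weight $vX_a-X_b$. It also changes the sign of the root $X_b-X_a$ from negative to positive. So $D$ increases by $\ord(\gamma_{s_it}/\gamma_t)$, and (\ref{claim}) follows.

\medskip

Rescale the lattices of Theorem \ref{geo} so that $1_\lambda M=1_\lambda N=1_\lambda\Delta$. Then (b) holds with $D-D(\lambda)$ in place of $D$. Since $1_\lambda\Delta$ generates $\Delta$, we have $\Delta\subseteq M$ and $N\subseteq\Delta^\vee$. By (\ref{claim}),
$$[1_\omega N:1_\omega M]=\sum_t\ord\gamma_t=[1_\omega\Delta^\vee:1_\omega\Delta].$$
So both inclusions become equalities after applying $1_\omega$. Thus $M$ and $N^\vee$ are $\cS$-stable lattices that contain $\Delta$ and have the same $\omega$-part as $\Delta$. By (\ref{split}), both equal $\Delta$. The Theorem now follows from Theorem \ref{geo}(a).
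\end{proof}

\section{\bf The Cherednik situation}

We use the conventions of [Gr, \S4]. Let $c_0$ and $d_k$, for $k\in\Z/r$, be complex numbers; only the differences of the $d_k$ matter. Put $h=rc_0$ and $c(b)=d_{k(b)}+h\ct b$. We deform by scaling the parameters, and write $\tilde g=(1+\eps)g$ for $g\in\C$.

Let $\HH$ be the rational Cherednik algebra of $G(r,1,n)$ over $\bO$, with Planck constant $1$ and parameters $\tilde c_0,\tilde d_k$. It is generated by the group, the coordinates $x_i$ and the Dunkl operators $y_i$. Its standard module $\Delta=\Delta(\lambda)$ is $\bO[x_1,\dots,x_n]$ tensored with the irreducible representation $\lambda$ of the group. It carries a symmetric bilinear form, unimodular in degree $0$, for which $x_i$ is adjoint to $y_i$ and each group element is adjoint to its transpose. The Jantzen filtration is taken degree by degree.

Twisting by the sign character of $\Sym_n$ changes the sign of $c_0$. Until the end of the proof of Theorem \ref{cher}, we assume that $h$ is neither zero nor a negative real number.

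\medskip

Let $z_i$ be the Dunkl--Opdam operators. Let $\beta_i\in\Z/r$ be the exponent of the eigenvalue of the $i$th diagonal generator of the group, and put $u_i=z_i-\tilde d_{\beta_i-1}$. The $u_i$ and the functions of the $\beta_i$ generate a commutative subalgebra $\cU$ of self-adjoint operators. Extend the indices to $\Z$ by
$$u_{i+n}=u_i+1,\qquad\beta_{i+n}=\beta_i-1,\qquad z_i=u_i+\tilde d_{\beta_i-1}.$$
The group $\widetilde W$ of $n$-periodic permutations of $\Z$ then acts on $\cU$. Let $w_i$ be its simple reflections, and let $\varpi(i)=i-1$. For $i\ne j$, on the components where $\beta_i=\beta_j$, put
$$\rho_{ij}=u_j-u_i,\qquad\alpha_{ij}=u_j-u_i+\tilde h.$$
We identify $(i,j)$ with $(i+n,j+n)$. We call $\rho_{ij}$, $\alpha_{ij}$ and $z_i$ the {\em forms}. The {\em upper} forms are the $\rho_{ij},\alpha_{ij}$ with $i<j$ and the $z_i$ with $i\ge1$.

The algebra $\HH$ is generated by $\cU$, the transpositions $s_i$, the element $\Phi=x_ns_{n-1}\cdots s_1$ and its adjoint $\Psi$. It acts faithfully on $\cU$ by
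\begin{equation}\label{poly}
\Phi=\varpi,\qquad\Psi=z_1\varpi^{-1},\qquad
s_i=\begin{cases}\alpha_{i,i+1}\,\rho_{i,i+1}^{-1}(1-w_i)-1&\text{where }\beta_i=\beta_{i+1},\\ -w_i&\text{elsewhere.}\end{cases}
\end{equation}
This is the representation of [We2, \S2], after renumbering, twisting by the sign, and moving the linear factor from one shift operator to the other.

\medskip

We recall the eigenbasis $\{f_{\bm,t}\}$ of $\Delta\otimes\bK$ from [Gr, \S5]. Here $\bm\in\Z_{\ge0}^n$ and $t$ is a standard tableau. The vector $f_{\bm,t}$ has degree $\sum m_i$, the basis is unitriangular with respect to an $\bO$-basis of $\Delta$, and the $f_{0,t}$ have unit norm. The eigenvalues are
\begin{equation}\label{eig}
u_i=m_i+1-\tilde c(b_i),\qquad\beta_i=k(b_i)-m_i,
\end{equation}
where $b_1,\dots,b_n$ is an ordering of the nodes of $\lambda$. We have $b_i=t(i)$ if $\bm$ is strictly increasing, and $b_i=t(n+1-i)$ if $\bm=0$. These eigenvalues are distinct over $\bK$, so the generic results of [Gr] apply and the basis is orthogonal.

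Every $f_{\bm,t}$ is reached from $f_{0,t}$ by steps of two kinds.
\begin{enumerate}
\item[(S1)] The operator $\Phi$ replaces $\bm$ by $(m_2,\dots,m_n,m_1+1)$. It multiplies the norm by the eigenvalue of $\Psi\Phi=z_1$.
\item[(S2)] If $m_i<m_{i+1}$, the self-adjoint intertwiner $\sigma_i$ interchanges these two entries. It multiplies the norm by the eigenvalue of $\sigma_i^2$. This is $\alpha_{i,i+1}\alpha_{i+1,i}/\rho_{i,i+1}\rho_{i+1,i}$ if $\beta_i=\beta_{i+1}$, and $1$ otherwise.
\end{enumerate}
All these factors are nonzero, so $\Delta\otimes\bK$ is simple.

A {\em weight} $\ba$ is a maximal ideal of $\cU$ containing $\eps$. The module $\Delta$ is the orthogonal sum of its generalized weight spaces $\Delta_\ba$, each of which lies in a single degree. Project each vector of the above $\bO$-basis to the weight space of its leading term. The result is again unitriangular, hence a basis of $\Delta$. Therefore
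\begin{equation}\label{gram}
[\Delta_\ba^\vee:\Delta_\ba]=\sum_{f_{\bm,t}\text{ of weight }\ba}\ord\langle f_{\bm,t},f_{\bm,t}\rangle.
\end{equation}

Let $\hat\cU_\ba$ be the completion of $\cU$ at $\ba$. Let $\delta_\ba$ be the product of the finitely many upper forms $\alpha_{ij}$ and $z_i$ that vanish at $\ba$, and put
$$\Lambda_\ba=(\hat\cU_\ba\supseteq\delta_\ba\hat\cU_\ba).$$
These are completed pairs as in Section 4, as we now check. By (\ref{eig}), all eigenvalues on $\Delta\otimes\bK$ lie in one $\widetilde W$-orbit. In the corresponding orbit of weights, choose $\ba^0$ whose stabilizer is a Young subgroup $W\subseteq\Sym_n$. Use the coordinates $\tau_i=u_i-(1+\eps)u_i(\ba^0)$ for $1\le i\le n$.

The $\rho_{ij}$ vanishing at $\ba^0$ are the roots of a group $G$ with Weyl group $W$. The other vanishing forms become $\tau_j-\tau_i-m\eps$ or $\tau_i-m\eps$, with $m\in\Z$. They are the weights of a sum $E$ of $\Hom$-spaces and vector representations of $G\times\Gm$. Carry each $\ba$ to $\ba^0$ so that its upper vanishing roots become the positive roots. The factors of $\delta_\ba$ then define a $B$-stable subspace of $E$, because $\alpha_{ij}+\rho_{jk}=\alpha_{ik}=\rho_{ij}+\alpha_{jk}$ and $z_i+\rho_{ij}=z_j$.

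Condition $(*)$ holds. Indeed, no upper $\alpha_{ij}$ with $i\equiv j\bmod n$ vanishes, since $h$ is not a negative integer. Also, no two forms $\alpha_{ij}$ sum to zero, since $h\ne0$. Finally, (\ref{eig}) shows that the $\tau_i$ have eigenvalues in $\Z\eps$.

\medskip

For $g=\sum g_ww\in\HH$, put $g_{\bb\ba}=\sum_{w\ba=\bb}g_ww$. Let $\HH_{\bb\ba}$ be the left $\hat\cU_\bb$-span of these operators. The bimodule $\hat\cU_\bb\,g\,\cU$ is finitely generated over the complete local ring $\hat\cU_\bb$, so it splits according to right weights. Hence $\hat\cU_\bb\otimes_\cU\HH=\bigoplus_\ba\HH_{\bb\ba}$. It follows that $\HH_{\bb\ba}$ acts from $\Delta_\ba$ to $\Delta_\bb$, compatibly with composition, and that $g_{\bb\ba}$ acts as the corresponding block of $g$. Compare [We2, \S3].

\begin{lemma}\label{wt}
We have $\HH_{\bb\ba}=\Hom(\Lambda_\ba,\Lambda_\bb)$.
\end{lemma}

\begin{proof}
The element $\varpi$ maps the upper forms onto the upper forms together with $z_0$. The element $\varpi^{-1}$ maps them onto those other than $z_1$. The element $w_i$ permutes the upper forms other than $\rho_{i,i+1}$ and $\alpha_{i,i+1}$. So the blocks of the generators (\ref{poly}) are morphisms of pairs, which gives one inclusion.

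The group $\widetilde W$ acts simply transitively on the chambers of the arrangement $p_i\in\Z$, $p_i-p_j\in\Z$ in $\mathbb R^n$. The neighbours of the chamber $0<p_1<\dots<p_n<1$ are its images under $w_1,\dots,w_{n-1},\varpi^{\pm1}$. For $w\in\widetilde W$, multiply the generators $s_i,\Phi,\Psi$ along a minimal gallery to $w$. No wall is crossed twice, so the product is $C_ww$ plus terms with shorter galleries. Up to sign, $C_w$ is the product of the upper $\alpha_{ij},z_i$ that are not $w$-images of upper forms, divided by the analogous product of the $\rho_{ij}$.

If $w\ba=\bb$, then $C_w$ is a unit of $\hat\cU_\bb$ times the leading coefficient in (\ref{lead}). We have thus found $|W|$ elements of $\HH_{\bb\ba}$ whose coefficient matrix has the same determinant, up to a unit, as that of the basis $\{\psi_w\}$. They are therefore a basis of $\Hom(\Lambda_\ba,\Lambda_\bb)$.
\end{proof}

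\begin{thm}\label{cher}
For all complex parameters $c_0,d_k$ and all $\lambda$, the Jantzen layers of the standard module $\bar\Delta(\lambda)$ are semisimple.
\end{thm}

\begin{proof}
Choose $l$ so large that every composition factor of $\bar\Delta$ has a nonzero part in degree at most $l$. Truncation to these degrees then preserves the lattice of submodules of each layer. By Lemma \ref{wt}, Theorem \ref{geo} applies to $V=\Delta_{\le l}\otimes\bK$. Write $D(\bm,t)$ for the number (\ref{D}) attached to $f_{\bm,t}$. We claim that
\begin{equation}\label{claim2}
D(\bm,t)-D(0,t)=\ord\langle f_{\bm,t},f_{\bm,t}\rangle.
\end{equation}
By (\ref{eig}), the eigenvalue of a form can be written $m-\tilde g$, with $m\in\Z$ and $g\in\C$. If it vanishes modulo $\eps$, it equals $-m\eps$.

Step (S1) removes $z_1$ from the upper forms. For this form $m=m_1+1>0$, so $D$ increases by $\ord z_1$. Step (S2) removes $\alpha_{i,i+1}$ and $\rho_{i,i+1}$, for which $m>0$. It adds $\alpha_{i+1,i}$ and $\rho_{i+1,i}$, for which $m<0$. So $D$ increases by $\ord\sigma_i^2$. This proves (\ref{claim2}).

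All $G(r,1,n)$-stable lattices in the degree $0$ part of $V$ are proportional. We can therefore rescale $M$ and $N$ to agree with $\Delta$ in degree $0$. Then $\Delta_{\le l}\subseteq M$ and $N\subseteq\Delta_{\le l}^\vee$. The rescaling adds a constant to $D$ in Theorem \ref{geo}(b), after which $\sum_tD(0,t)=0$. Summing (\ref{claim2}) and using (\ref{gram}), we get $[N:M]=[\Delta_{\le l}^\vee:\Delta_{\le l}]$. So both inclusions are equalities, and Theorem \ref{geo}(a) applies.

\medskip

It remains to treat $c_0=0$. Then $\HH=\HH_1^{\otimes n}\rtimes\Sym_n$, where $\HH_1$ is the algebra for $n=1$. The algebra $\HH_1$ does not depend on $c_0$, so the Theorem is already proved for it. Over $\HH_1^{\otimes n}$, the module $\Delta$ is an orthogonal sum of tensor products of standard modules. Its layers are therefore sums of outer tensor products of semisimple modules. By averaging over $\Sym_n$, they are semisimple over $\HH$.
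\end{proof}

\section{\bf The Fock space}

Fix $e\ge2$ and a multicharge $\kappa\in\Z^r$. The residue of a node $b$ is $\kappa_{k(b)}+\ct b$ modulo $e$. For nodes of equal residue, write $a\prec b$ if
$$(\kappa_{k(a)}+\ct a,\ k(a))<(\kappa_{k(b)}+\ct b,\ k(b))$$
lexicographically. For an addable node $b$ of $\mu$, let $N(\mu,b)$ be the number of addable nodes $a\prec b$ minus the number of removable nodes $a\prec b$. The generator $f_i$ of $U_q(\widehat{\mathfrak{sl}}_e)$ acts on the Fock space by
$$f_i|\mu\rangle=\sum_{b\text{ addable, of residue }i}q^{N(\mu,b)}|\mu\cup b\rangle.$$
For a standard tableau $t$, let $\deg t$ be the sum of these exponents as its nodes are added in order.

This is Uglov's Fock space [U] of multicharge $(-\kappa_r,\dots,-\kappa_1)$, relabelled by transposing the components and reversing their order. Its canonical basis is $\mathbf G(\mu)=\sum_\lambda d_{\lambda\mu}(q)|\lambda\rangle$, with $d_{\lambda\mu}\in\delta_{\lambda\mu}+q\Z[q]$. These vectors and $|\emptyset\rangle$ are fixed by a bar involution that commutes with the $f_i$. We consider two cases.
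\begin{enumerate}
\item[(C)] The multicharge is arbitrary. We take category $\mathcal O$ of $\bar\HH$, with $c_0=1/e$ and $d_k=r\kappa_k/e+k$ for $1\le k\le r$.
\item[(S)] We have $\kappa_k-\kappa_{k+1}\ge n$ for all $k$. We take the finite dimensional $\bar\cS$-modules, with $\zeta$ a primitive $e$th root of unity, $\xi_k=\zeta^{\kappa_k}$, and any $\theta$ as in (\ref{par}).
\end{enumerate}
Let $L(\mu)$ be the head of $\bar\Delta(\mu)$. We quote the following result. Case (C) is proved in [RSVV], [Lo], [SVV] and [We1, Theorems A--C]. Case (S) reduces to it by [Ro, \S6] and [We1, \S2.1]; see also [SW] and [Mk].

\begin{thm}\label{known}
In both cases the category is equivalent to the modules over a finite dimensional Koszul algebra. Each $\bar\Delta(\lambda)$ has a graded lift generated in degree $0$, in which $L(\mu)$ has graded multiplicity $d_{\lambda\mu}(q)$.
\end{thm}

A Koszul algebra is generated in degrees $0$ and $1$, so $\rad^m\bar\Delta(\lambda)$ is the part of Koszul degree at least $m$. We come to the main result.

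\begin{thm}\label{main}
In both cases the Jantzen filtration of $\bar\Delta(\lambda)$ equals its radical filtration and its grading filtration. In particular, for all multipartitions $\lambda,\mu$ of $n$,
$$\sum_{m\ge0}\,[J^m/J^{m+1}:L(\mu)]\,q^m=d_{\lambda\mu}(q).$$
\end{thm}

\begin{proof}
We first construct an exact functor $\Omega$ to vector spaces such that, for all $\lambda$,
\begin{enumerate}
\item[(i)] $\dim\Omega\bar\Delta(\lambda)$ is the number of standard $\lambda$-tableaux;
\item[(ii)] $\sum_{m>0}\dim\Omega J^m=\sum_t\deg t$, summed over these tableaux;
\item[(iii)] $\Omega$ kills no nonzero submodule of $\bar\Delta(\lambda)$.
\end{enumerate}

In case (S), let $\Omega$ be multiplication by $1_\omega$. Then (i) is clear, and (iii) follows from (\ref{split}). For (ii) we use the closed form of (\ref{gamma}); see [JM, \S3] and [HM]. Up to a unit, adding a node $b$ to a shape $\mu$ multiplies the norm by $\prod_a(X_b-X_a)^{\pm1}$. Here $a$ runs over the addable nodes (exponent $+1$) and the removable nodes (exponent $-1$) of $\mu$ in later rows than $b$. The difference $X_b-X_a$ has valuation $1$ if $a\prec b$, and is a unit otherwise. So $\ord\gamma_t=\deg t$. For $r=1$ this is [RH, Theorem 1], up to conjugation.

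\medskip

In case (C), fix a constant $C$ that is large compared with $n$ and the parameters. Call a weight of a standard module {\em deep} if $u_1$ and all $u_{i+1}-u_i$, for $1\le i<n$, exceed $C$. If $f_{\bm,t}$ has a deep weight $\ba$, then $0\ll m_1\ll\dots\ll m_n$. By (\ref{eig}),
$$u_i(\ba)+\beta_i(\ba)\equiv1-\tfrac re\bigl(\kappa_{k(t(i))}+\ct t(i)\bigr)\pmod{r\Z}.$$
So $\ba$ determines a residue sequence, and $\dim\bar\Delta(\lambda)_\ba$ counts the standard $\lambda$-tableaux with that sequence. Choose one deep weight for each residue sequence that occurs. Let $\Omega$ be the sum of these generalized weight spaces. This gives (i).

Multiplying the factors in (S1) and (S2), as in [Gr, Theorem 6.1], shows that the norm of $f_{\bm,t}$ for strictly increasing $\bm$ is a unit times
$$\prod_{j}\ \prod_{m=1}^{m_j}\bigl(m-\tilde c(b_j)+\tilde d_{k(b_j)-m}\bigr)\ 
\prod_{i<j}\ \prod_{\substack{0<m<m_j-m_i\\ m\equiv k(b_j)-k(b_i)\ (r)}}
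\frac{(m-\tilde c(b_j)+\tilde c(b_i))^2-\tilde h^2}{(m-\tilde c(b_j)+\tilde c(b_i))^2},$$
where $b_i=t(i)$. For our parameters, $a\prec b$ holds exactly when $c(b)-c(a)$ is a positive integer congruent to $k(b)-k(a)$ modulo $r$. Fix $j$. In each component, let $\phi$ be the indicator function of the contents of the nodes $a\prec b_j$. At a deep weight, the valuation of the factors indexed by $j$ is the left side of (\ref{addrem}), summed over the components of $\{b_1,\dots,b_{j-1}\}$. So the norm has valuation $\deg t$, and (\ref{gram}) gives (ii).

Let $L\ne0$ be a submodule of $\bar\Delta(\lambda)$. It is torsion free over $\C[x_1,\dots,x_n]$, so $\dim L_{\le l}$ grows like $l^n$. The weights with some $|u_i|\le C$ or some $|u_i-u_j|\le C$ contribute only $O(l^{n-1})$. So $L$ has a weight where all these numbers exceed $C$. The $\sigma_i$ are invertible there, and they sort it into a deep weight $\ba$. The standard modules span the Grothendieck group, so $\dim L_\ba$ depends only on the residue sequence of $\ba$. This proves (iii).

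\medskip

We now treat the two cases together. Write
$$\Bigl(\sum_if_i\Bigr)^n|\emptyset\rangle=\sum_\lambda\sum_tq^{\deg t}|\lambda\rangle=\sum_\mu p_\mu(q)\,\mathbf G(\mu).$$
The $p_\mu$ are bar invariant, so $p_\mu'(1)=0$. The decomposition matrix is invertible, so (i) and Theorem \ref{known} give $p_\mu(1)=\dim\Omega L(\mu)$. Differentiating the coefficient of $|\lambda\rangle$ at $q=1$ and using (ii), we find
$$\sum_{m>0}\dim\Omega J^m=\sum_\mu d_{\lambda\mu}'(1)\dim\Omega L(\mu)=\sum_{m>0}\dim\Omega\rad^m\bar\Delta(\lambda).$$
By Theorems \ref{schur} and \ref{cher}, $J^m\supseteq\rad^m\bar\Delta(\lambda)$. Hence $\Omega$ kills $J^m/\rad^m\bar\Delta(\lambda)$ for every $m$.

Pass to the Koszul algebra. Let $\mathbf e$ be the idempotent of degree $0$ belonging to the simple modules that $\Omega$ does not kill. Then $\mathbf eJ^m$ lies in degrees $\ge m$ for every $m$. Suppose that some $y\in J^m$ has a nonzero component $y_j$ of degree $j<m$. By (iii), there is a homogeneous element $g$, say of degree $k$, with $\mathbf egy_j\ne0$. But $g$ lies in the $k$th power of the radical and the layers are semisimple, so $\mathbf egy\in\mathbf eJ^{m+k}$. This is impossible, since $j+k<m+k$. Thus $J^m=\rad^m\bar\Delta(\lambda)$.
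\end{proof}

Applying $1_\omega$ gives the statement for the Specht modules $1_\omega\bar\Delta(\lambda)$.

\begin{cor}
In case {\rm(S)}, the Jantzen layers of the Specht module labelled by $\lambda$ are semisimple. The multiplicity of a simple module $1_\omega L(\mu)\neq0$ in the $m$th layer is the coefficient of $q^m$ in $d_{\lambda\mu}(q)$.
\end{cor}

These polynomials are the graded decomposition numbers of [BK]. The grading of Theorem \ref{known} is compatible with that of [BK], by [We1, Theorem A]. So the Jantzen filtration of a Specht module is its grading filtration in every level.

\medskip
\noindent{\bf Remark:} After completion, Yvonne's modular system is case (S) with $\theta_k=\kappa_k-ek/r$. So Theorem \ref{main} proves the conjecture of [Y]. Here we take dominance of the multicharge as in the example following that conjecture, and we conjugate the multicharge together with the multipartitions. Case (C) gives the extension to arbitrary multicharges that [Y] anticipates.

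\medskip
\noindent{\bf Example:} Let $e=3$, $\kappa=(4,-3)$ and $\lambda=((3),\emptyset)$. The Specht module has rank one, and its norm is a unit times $(1+v+v^2)(v^2Q_1-Q_2)$, of valuation $2$. The canonical basis is tabulated in [Y]. Theorem \ref{main} gives the Jantzen layers of $\bar\Delta(\lambda)$ as
$$L((3),\emptyset),\qquad L((2,1),\emptyset)\oplus L(\emptyset,(3)),\qquad L((2),(1)).$$
Only the last of them survives in the Specht module.

\medskip
\noindent{\bf Remark:} Outside the cases (C) and (S), we have proved only that the layers are semisimple. The proof of Theorem \ref{schur} also needs the $\theta_k$ to be rational. For the $p$-adic valuations considered at the end of [RH], the analogue of Theorem \ref{main} is false. Indeed, the Gram matrix of the Specht module $S^{(n-1,1)}$ of $\Sym_n$ has elementary divisors $1,\dots,1,n$. For $n=p^2$, its first Jantzen layer is therefore zero and its second is not.

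\end{document}
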